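\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,enumitem,hyperref}
\setlist[enumerate]{label=\emph{(\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}\newcommand{\cT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}\newcommand{\fP}{\mathfrak P}
\newcommand{\bn}{\mathbf n}\newcommand{\bk}{\mathbf k}
\newcommand{\eps}{\varepsilon}\newcommand{\sR}{{}^*\R}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
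\DeclareMathOperator{\st}{st}\DeclareMathOperator{\val}{val}

\begin{document}
\title[HLS inequalities under arbitrary bubbling]{Discrete critical values and stability under arbitrary bubbling for Hardy--Littlewood--Sobolev inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study almost critical points of the Hardy--Littlewood--Sobolev and fractional Sobolev inequalities with no assumption on their sign or on the bubbles they form. Let $n\ge1$, let $p\ge3$ be an odd integer and let $s=\frac{n(p-1)}{2(p+1)}$. We show that the energies of the solutions of $(-\Delta)^su=u^p$ in $\dot H^s(\R^n)$ have no finite accumulation point. We also show that every $u$ of bounded energy satisfies
\[
\Big\|u-\sum_jW_j\Big\|_{\dot H^s}\le C\,\|(-\Delta)^su-u^p\|_{\dot H^{-s}}^{\theta}
\]
for some weakly interacting exact solutions $W_j$, which may change sign and be degenerate. Both facts follow from a theorem on nonlocal scale invariant polynomial systems. It also applies to non-conformal Hardy--Littlewood--Sobolev inequalities and to the energy critical Hartree equation in every dimension $n\ge5$.
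\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background}
Let $0<s<n/2$ and $p=\frac{n+2s}{n-2s}$. The fractional Sobolev inequality $S\|u\|_{L^{p+1}}\le\|u\|_{\dot H^s}$ is the dual form of the conformally invariant Hardy--Littlewood--Sobolev (HLS) inequality. Its Euler--Lagrange equation is
\begin{equation}\label{EL}
(-\Delta)^su=|u|^{p-1}u,\qquad u\in\dot H^s(\R^n),
\end{equation}
and the positive solutions are the Talenti bubbles \cite{Lieb,CLO}. Set $\Gamma(u)=\|(-\Delta)^su-|u|^{p-1}u\|_{\dot H^{-s}}$. By the work of Struwe \cite{Struwe} and G\'erard \cite{Gerard}, a bounded sequence with $\Gamma(u_k)\to0$ splits, along a subsequence, into finitely many rescaled solutions of \eqref{EL}.

When the pieces are Talenti bubbles the rate is known. It was found for $s=1$ by Ciraolo, Figalli and Maggi \cite{CFM}, Figalli and Glaudo \cite{FG}, and Deng, Sun and Wei \cite{DSW}. Aryan \cite{Aryan} treated $s\in(0,1)$, and Chen, Kim and Wei \cite{CKW} the full range of $s$.

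\begin{theorem}[\cite{CFM,FG,DSW,Aryan,CKW}]\label{known}
Let $u\ge0$ have energy $\|u\|_{\dot H^s}^2$ between $\nu-\frac12$ and $\nu+\frac12$ times that of a bubble, and let $\Gamma=\Gamma(u)$ be small. Then there are Talenti bubbles $U_1,\dots,U_\nu$ with
\[
\Big\|u-\sum_jU_j\Big\|_{\dot H^s}\le C\begin{cases}\Gamma&\text{if }n<6s,\\ \Gamma|\log\Gamma|^{1/2}&\text{if }n=6s,\\ \Gamma^{p/2}&\text{if }n>6s.\end{cases}
\]
\end{theorem}

The qualitative decomposition needs no sign condition. Without one, however, its pieces may be any of the many sign-changing solutions \cite{Ding,DMPP,GM}, and the same happens for the heat flow \cite{Aryan2}. These solutions are not classified and are not known to be nondegenerate. Two questions arise. Does the decomposition still hold with a rate? Is the energy still quantized, that is, do the energies of solutions form a discrete set?

For analytic nonlinearities, the \L ojasiewicz--Simon inequality \cite{Simon} answers both questions near a single solution, but it does not survive bubbling. Weth \cite{Weth} proved, for $s=1$, a gap above twice the energy of a bubble. Inequalities of \L ojasiewicz type near particular bubble trees are obtained in \cite{MRS,Rupflin,JXZ}. These works identify a leading term in the interaction of the bubbles and show that it does not vanish. For Talenti bubbles of both signs this already leads to a conjecture of Bahri and Xu \cite{BX,CGJL}. For arbitrary solutions there may be no leading term at all.

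We answer both questions, in every dimension, whenever the nonlinearity in \eqref{EL} is a polynomial.

\begin{theorem}\label{thmS}
Let $n\ge1$, let $p\ge3$ be an odd integer, let $s=\frac{n(p-1)}{2(p+1)}$, and let $\Lambda>0$.
\begin{enumerate}
\item The energy takes finitely many values on the solutions of \eqref{EL} with $\|u\|_{\dot H^s}\le\Lambda$.
\item There are $C,\theta>0$ such that for every $u$ with $\|u\|_{\dot H^s}\le\Lambda$ there are nonzero solutions $W_1,\dots,W_\nu$ of \eqref{EL}, $0\le\nu\le C$, with
\[
\Big\|u-\sum_jW_j\Big\|_{\dot H^s}+\sum_{j\ne l}|\langle W_j,W_l\rangle_{\dot H^s}|\le C\,\Gamma(u)^\theta .
\]
\end{enumerate}
\end{theorem}

Examples are $(n,s)=(2,\frac12)$, $(3,\frac34)$, and $s=2$ with $n=5,6,8$. By (i), there is a gap above every energy level, and a sign-changing solution of least energy exists as soon as some sign-changing solution does.

Conformal invariance plays no role in the proof. Write $I_\alpha f=|x|^{\alpha-n}*f$.

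\begin{theorem}\label{thmH}
\begin{enumerate}
\item Let $n\ge1$, let $p,q\ge3$ be odd integers and let $\alpha=n-\frac n{p+1}-\frac n{q+1}$. The critical values of the HLS quotient
\[
\frac{\int f\,I_\alpha g}{\|f\|_{L^{(q+1)/q}}\|g\|_{L^{(p+1)/p}}}
\]
can accumulate only at $0$.
\item For $n\ge5$, the energies of the solutions $u\in\dot H^1(\R^n)$ of $-\Delta u=(|x|^{-4}*u^2)u$ have no finite accumulation point.
\end{enumerate}
\end{theorem}

Both theorems are special cases of one result.

\begin{definition}
A \emph{critical polynomial system} is an equation
\[
u=\cT(u):=\big(I_{\alpha_i}P_i(u)\big)_{i=1}^N,\qquad u\in X:=\prod_{i=1}^NL^{r_i}(\R^n).
\]
Here $r_i>1$ and $\alpha_i>0$ are rational, with $\frac1{r_i^*}:=\frac1{r_i}+\frac{\alpha_i}n<1$. Each $P_i$ is a real polynomial whose monomials $u^\beta$ satisfy $|\beta|\ge2$ and $\sum_j\beta_j/r_j=1/r_i^*$.
\end{definition}

By the HLS inequality, $\cT$ is a bounded polynomial map on $X$. It commutes with the isometries $u\mapsto u[z,\lambda]=(\lambda^{n/r_i}u_i(\lambda(\cdot-z)))_i$. We set
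\[
\delta(u)=\|u-\cT(u)\|_X,\qquad e(u)=\sum_i|u_i|^{r_i},\qquad Q(u,u')=\int\min\{e(u),e(u')\}.
\]
Two solutions are \emph{equivalent} if one can pass from one to the other by finitely many of these isometries and Lipschitz paths of solutions.

\begin{theorem}\label{main}
Fix a critical polynomial system and $\Lambda>0$.
\begin{enumerate}
\item The solutions with $\|u\|_X\le\Lambda$ belong to finitely many equivalence classes.
\item There are $C,\theta>0$ such that for every $u$ with $\|u\|_X\le\Lambda$ there are nonzero solutions $W_1,\dots,W_\nu$, with $0\le\nu\le C$ and $\|W_j\|_X\le C$, such that
\[
\Big\|u-\sum_jW_j\Big\|_X+\sum_{j\ne l}Q(W_j,W_l)\le C\,\delta(u)^\theta .
\]
\end{enumerate}
\end{theorem}

The constants are not effective, and we do not determine the best $\theta$. The method says nothing about \eqref{EL} when $p$ is not an odd integer.

\subsection{Proof Sketch and Challenges}
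We reduce the equation near a bubble tree to a finite system $F(a,T)=0$. Here $a$ is a bounded parameter and $T_1,\dots,T_m\to\infty$ measure the lengths of the necks between the bubbles.

The first difficulty is nonlocality. A neck interacts with every other part of the tree, so it has no Cauchy data. We describe it instead by the map that sends the Riesz potentials entering it to the potentials leaving it.

The second difficulty is that $F$ is not analytic in $e^{-T_j}$. Its expansion contains powers of $T_j$, and we cannot expect it to converge. By integrating the Riesz kernel along complex contours, we show in Section~\ref{secneck} that the expansion holds with Gevrey bounds on horizontal strips of any width.

The third difficulty is that the lengths $T_j$ may have unrelated sizes, and $F$ may be smaller than every power of $e^{-\max T_j}$. In Section~\ref{seczero} we remove the longest necks by induction. The key point is that a formal identity forces a doubly exponential bound along a suitable complex curve, and hence an exact identity.

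This use of the Phragm\'en--Lindel\"of principle comes from Ilyashenko's work on Dulac's problem \cite{Il}. The closest earlier finiteness theorem that we know is that of Kaiser, Rolin and Speissegger \cite{KRS}, for non-resonant planar saddles. Our necks are resonant and infinite dimensional. The use of maximal nonsingular systems of equations follows Wilkie \cite{Wilkie}, and the tree construction follows Parker \cite{Parker}.

\section{Proof of the Main Theorem}
We first prove Theorem~\ref{main} assuming Propositions~\ref{propneck} and~\ref{propzero} below. They are established in the next two sections. Two standard lemmas are proved in the Appendix.

\subsection{The Neck Problem}
A \emph{half-strip} is a set $\{\re T>R,\ |\im T|<Y\}$. A statement holds \emph{on half-strips} if for every $Y$ it holds for some $R$.

\begin{definition}\label{defneck}
A \emph{neck map} is a map $\bn$ into a complex Banach space, holomorphic on half-strips, for which there are polynomials $p_j$ and a number $\gamma\ge1$ such that on half-strips
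\begin{equation}\label{gev}
\Big\|\bn(T)-\sum_{1\le j<K}p_j(T)e^{-jT}\Big\|\le\big(C(K|T|)^\gamma e^{-\re T}\big)^K\qquad\text{for all }K\ge1 .
\end{equation}
The constant $C$ may depend on $Y$, but $\gamma$ may not. A \emph{neck function} centred at $a_0$ is a function
\[
F(a,T_1,\dots,T_m)=\Phi(a,\bn(T_1),\dots,\bn(T_m)),
\]
real for real arguments, with $\Phi$ holomorphic near $(a_0,0)$. It is analytic on a \emph{box} $\{|a-a_0|<\varrho,\ T_j>1/\varrho\}$.
\end{definition}

Note that \eqref{gev} implies $\|p_j(T)\|\le(C(j|T|)^\gamma)^j$. Direct sums of neck maps are neck maps, and so are derivatives, by Cauchy's formula.

Put $y=e^{-t}\omega$ with $\omega\in S^{n-1}$, and $v_i=|y|^{n/r_i}u_i$. This is an isometry of $X$ onto $\prod L^{r_i}(\R\times S^{n-1})$. It turns $\cT(u)_i$ into $G_i*P_i(v)$, where
\[
G_i(t,\omega,\omega')=\begin{cases}e^{-\mu_it}k_i(e^{-t}\omega,\omega'),&t>0,\\ e^{\mu_i't}k_i(e^{t}\omega,\omega'),&t<0,\end{cases}\qquad k_i(y,\omega')=(1-2y\cdot\omega'+y\cdot y)^{\frac{\alpha_i-n}2}.
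\]
The numbers $\mu_i=n/r_i$ and $\mu_i'=n-\alpha_i-\mu_i$ are positive and rational. Let $D$ be a common denominator, and let $\kappa=\frac12\min_i\{\mu_i,\mu_i'\}$.

Let $\cE$ be the space of $\C^N$-valued functions that are continuous on the union of the closed real unit ball and the closed ball of radius $\frac14$ in $\C^n$, and holomorphic inside the latter. We give it the supremum norm. The potential of a source outside the unit ball restricts to an element of $\cE$. The potential of a source inside it equals $|y|^{\alpha_i-n}b_i(y/|y|^2)$ for $|y|\ge1$, with $b\in\cE$, and we identify it with $b$.

Consider the neck $e^{-L}<|y|<1$. Let $b$ and $b'$ be the potentials of the sources on its outer and inner sides, the latter rescaled so that the inner sphere has radius one. The equation on the neck reads
\begin{multline}\label{neck}
v_i(t,\omega)=e^{-\mu_it}b_i(e^{-t}\omega)+e^{-\mu_i'(L-t)}b_i'(e^{-(L-t)}\omega)\\
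+\int_0^L\!\!\int_{S^{n-1}}G_i(t-t',\omega,\omega')P_i(v(t',\omega'))\,d\omega'dt'.
\end{multline}
The potentials that leave the neck on the inner and outer sides are
\begin{equation}\label{out}
\begin{aligned}
c_i(y)&=e^{-\mu_iL}b_i(e^{-L}y)+\int_0^L\!\!\int e^{-\mu_i(L-t')}k_i(e^{-(L-t')}y,\omega')P_i(v),\\
c_i'(y)&=e^{-\mu_i'L}b_i'(e^{-L}y)+\int_0^L\!\!\int e^{-\mu_i't'}k_i(e^{-t'}y,\omega')P_i(v).
\end{aligned}
\end{equation}
We write $S_L(b,b')=(c,c')$ and $h_L(t)=e^{-\kappa\re t}+e^{-\kappa\re(L-t)}$. The case $L=\infty$ means two separate half-infinite necks, one determining $c'$ from $b$ and the other $c$ from $b'$.

\begin{proposition}\label{propneck}
There are $\varrho_0,C>0$ such that for $\|b\|,\|b'\|<\varrho_0$ and large $L\le\infty$, equation \eqref{neck} has a unique solution with $|v|\le C\varrho_0h_L$. It depends holomorphically on the data. If $L\to\infty$ and the data converge, then $v$ converges near each end, locally uniformly, to the solution for $L=\infty$. The map $T\mapsto S_{DT}-S_\infty$ is a neck map with values in the space of bounded holomorphic maps from this set of data to $\cE^2$.
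\end{proposition}

\begin{proposition}\label{propzero}
Let $F$ be a finite family of neck functions centred at $a_0$, and fix a box on which they are analytic. Let $x_k=(a^k,T^k)$ with $a^k\to a_0$ and every $T_j^k\to\infty$. Put $\tau_k=1+\max_jT_j^k$, or $\tau_k=1$ if $m=0$.
\begin{enumerate}
\item If $F(x_k)=0$, then infinitely many $x_k$ lie on one connected analytic submanifold of the box on which $F=0$.
\item If $|F(x_k)|\le\delta_k$, where $\delta_k>0$ and $\tau_k^{-1}\log(1/\delta_k)\to\infty$, then there is $\theta>0$ such that, for infinitely many $k$, $F$ has a zero $x_k'$ with $|x_k-x_k'|\le\delta_k^\theta$.
\end{enumerate}
\end{proposition}

\subsection{The Bubble Tree}
Let $u_k$ be bounded in $X$, with $\delta(u_k)\to0$ and $\|u_k\|_X$ bounded away from zero. We pass to subsequences freely. By Lemma~\ref{profile},
\[
u_k=\sum_jW_j[z_j^k,\lambda_j^k]+o(1)
\]
with nonzero solutions $W_j$. Call the sequences $(z_j^k,\lambda_j^k)$ \emph{frames}. Two frames are equivalent if $\lambda_i/\lambda_j+\lambda_j/\lambda_i+\lambda_i\lambda_j|z_i-z_j|^2$ stays bounded. Say that $j$ is \emph{below} $i$ if $\lambda_j/\lambda_i\to\infty$ and $\lambda_i|z_j-z_i|$ stays bounded. The frames above a given one are totally ordered.

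For each pair $i,j$ we add the frame $(z_i,(\lambda_i^{-1}+\lambda_j^{-1}+|z_i-z_j|)^{-1})$, with profile $0$, unless an equivalent frame is already present. It is the lowest frame that is above or equivalent to each of the two. The frames now form a rooted tree, and we rescale so that the root is $(0,1)$. If $j$ has parent $j^-$, then $\xi_j=\lambda_{j^-}(z_j-z_{j^-})$ converges to some $\xi_j^0$. Distinct children of a vertex have distinct limits. Removing any edge leaves a nonzero profile on each side.

By Lemma~\ref{profile}, $\mathrm{Id}-\cT'(W_j)$ is Fredholm of index zero on $X$. For each $j$ choose equally many test functions $\psi_l,\chi_l\in C_c^\infty(\R^n;\R^N)$ that vanish near the points $\xi^0$ of the children of $j$. We require that the $\psi_l$ span a complement of the range, and that the $\chi_l$ restrict to a basis of the dual of the kernel. Then
\begin{equation}\label{border}
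h=\cT'(W_j)h+\sum_l\beta_l\psi_l,\quad\langle h,\chi_l\rangle=0\qquad\Longrightarrow\qquad h=0,\ \beta=0 .
\end{equation}
From now on $l$ runs over the test functions of all the vertices.

Fix a large $R$. In the frame $j$, the \emph{thick part} $\Omega_j$ is the closed ball of radius $R$ minus the balls $B(\xi_i,1/R)$, where $i$ runs over the children of $j$. These balls and the exterior $\{|y|>R\}$ are the \emph{holes} of $\Omega_j$. The neck joining $\Omega_j$ to $\Omega_{j^-}$ has length
\[
DT_j=\log\big(R^{-2}\lambda_j/\lambda_{j^-}\big).
\]
Our parameters are $x=(a,\xi,T)$, with one number $a_l$ for each $l$. They determine all the frames. We write $x\to x^0$ for $(a,\xi,T)\to(0,\xi^0,\infty)$. Let $\sigma_x=\sum_jW_j[z_j,\lambda_j]$. Let $\psi_l^x\in X$ and $\chi_l^x\in X^*$ be the test functions, transported isometrically to their frames.

\subsection{Existence of the Approximation}
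\begin{lemma}\label{glue}
On a small box around $x^0$ there are neck functions $F_l$ and functions $U(x)\in X$ such that
\begin{equation}\label{Ueq}
U=\cT(U)+\sum_lF_l(x)\psi_l^x,\qquad\langle U,\chi_l^x\rangle=\langle W_j,\chi_l\rangle+a_l ,
\end{equation}
where $j$ is the vertex of $l$. On each neck the cylindrical form of $U$ is bounded by $Ch_L$. As $x\to x^0$, we have $F(x)\to0$ and $\|U(x)-\sigma_x\|_X\to0$.
\end{lemma}

\begin{proof}
The unknowns are the multipliers $F_l$, functions $u^j\in C(\Omega_j;\C^N)$, and an element $c_e\in\cE$ for each hole $e$. The element $c_e$ stands for the potential, outside $e$, of the sources in $e$, after $e$ is rescaled to unit size. Let $V^j=(I_{\alpha_i}(1_{\Omega_j}P_i(u^j)))_i$. On $\Omega_j$ we impose
\[
u^j=V^j+\sum_ec_e+\sum_lF_l\psi_l,\qquad\langle u^j-W_j,\chi_l\rangle=a_l,
\]
where the sums run over the holes and test functions of the vertex $j$. Let $b_e\in\cE$ be the rescaled restriction to $e$ of $V^j+\sum_{e'\ne e}c_{e'}$. If a neck joins the hole $e$ of a parent to the exterior hole $e'$ of a child, we impose
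\[
(c_{e'},c_e)=S(b_e,b_{e'}),\qquad S=S_\infty+\bn .
\]
We regard $\bn$ as a free parameter in the Banach space of Proposition~\ref{propneck}, one for each neck. For the exterior hole of the root we use a half-infinite neck.

To fix the domains, we pull back by $\Phi_\xi(y)=y+\sum_i\eta_i(y)(\xi_i-\xi_i^0)$. The cut-off functions $\eta_i$ equal one near $\xi_i^0$, have disjoint supports that avoid the test functions, and are chosen before $R$.

The equations are then holomorphic in all the unknowns and in $(a,\xi,\bn)$. Indeed, $|\Phi_\xi(y)-\Phi_\xi(y')|^2/|y-y'|^2$ is a polynomial in $\xi$ with bounded coefficients, and it equals one at $\xi^0$. Near a hole, $\Phi_\xi$ is the translation that moves the hole, so the potential of that hole does not depend on $\xi$ there. Elsewhere, and on the other holes, $c_e$ is evaluated well inside the complex ball, because $R$ is large.

For $(a,\xi,\bn)=(0,\xi^0,0)$ the vertices decouple. A solution is given by $F=0$, $u^j=W_j$ and the potentials of $P(W_j)$. To see this, note that by Lemma~\ref{decay} the cylindrical form of $W_j$ in each hole is $O(R^{-\kappa}e^{-\kappa t})$, and the data $b_e$ are $O(R^{-\kappa})$. So for large $R$, the function $W_j$ is the solution given by Proposition~\ref{propneck} on each half-infinite neck.

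Consider the linearization at this solution. The maps $u^j\mapsto V^j$ and $(u^j,c)\mapsto b_e$ have compact derivatives, by the Arzel\`a--Ascoli and Montel theorems. The linearization is therefore a compact perturbation of an invertible triangular operator. An element of its kernel extends, by the linearized neck equation, to an exponentially decaying function on each half-infinite neck. This gives a solution $h\in X$ of the system in \eqref{border}, so the element vanishes. Thus the linearization is invertible.

The implicit function theorem gives a solution that is holomorphic in $(a,\xi,\bn)$. Substituting $\bn=S_{DT_j}-S_\infty$ on each neck shows that the $F_l$ are neck functions; they are real by uniqueness. Define $U$ by $u^j$ on the thick parts and by \eqref{neck} on the necks. Using \eqref{out}, first from the leaves to the root and then back, we see that $c_e$ is the true potential of the part of $P(U)$ in $e$. This gives \eqref{Ueq}.

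As $x\to x^0$, $U$ converges to $W_j$ on each thick part and on any bounded portion of the adjacent necks. The bound $Ch_L$ controls the rest. Hence $\|U-\sigma_x\|_X\to0$.
\end{proof}

\subsection{Estimate of the Error}
\begin{lemma}\label{stab}
There are $\eta,C>0$ such that if $x$ lies in a small box and $u,u'$ are within distance $\eta$ of $\sigma_x$, then for every vector $\beta$,
\[
\|u-u'\|_X+|\beta|\le C\Big\|u-\cT(u)-u'+\cT(u')-\sum_l\beta_l\psi_l^x\Big\|_X+C\sum_l|\langle u-u',\chi_l^x\rangle| .
\]
\end{lemma}

\begin{proof}
Suppose not, and normalize a sequence of counterexamples with $\eta\to0$ and $x\to x^0$. Products of functions that live in inequivalent frames tend to zero, and $P'(0)=0$. We therefore obtain $h_k$ and $\beta^k$ with $\|h_k\|_X+|\beta^k|=1$, $\langle h_k,\chi_l^{x_k}\rangle\to0$ and
\[
h_k=\sum_j\cT'(W_j[z_j^k,\lambda_j^k])h_k+\sum_l\beta_l^k\psi_l^{x_k}+o(1).
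\]
In the frame $j$, the terms that belong to other frames tend weakly to zero. By \eqref{border}, $\beta^k\to0$ and $h_k$ tends weakly to zero in every frame. Since each $\cT'(W_j)$ is compact, the right-hand side tends to zero in $X$. This is a contradiction.
\end{proof}

Take the parameters $\xi^k,T^k$ of our sequence, and choose $a^k$ so that $u_k$ satisfies the constraints in \eqref{Ueq}. Then $x_k\to x^0$, and Lemma~\ref{stab} gives
\begin{equation}\label{close}
\|u_k-U(x_k)\|_X+|F(x_k)|\le C\delta(u_k).
\end{equation}
Next let $\tau=1+\max_jT_j$. When $x$ changes to a nearby point $x'$, the test functions change by at most $Ce^{C\tau}|x-x'|$ in norm. Lemma~\ref{stab} with $\beta=F(x)-F(x')$ gives
\begin{equation}\label{lip}
\|U(x)-U(x')\|_X\le Ce^{C\tau}|x-x'|,
\end{equation}
provided that the right-hand side is small.

\subsection{Conclusion}
\begin{proof}[Proof of Theorem~\ref{main}]
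Since $\|\cT(u)\|_X\le C\|u\|_X^2$ for small $u$, we have $\|u\|_X\le2\delta(u)$ near $0$. In particular, there is $m_0>0$ such that $\int e(W)\ge m_0$ for every nonzero solution $W$.

\emph{Step 1. Proof of (i).} Suppose that $u_k$ is a bounded sequence of pairwise inequivalent nonzero solutions. By \eqref{close}, after rescaling, $u_k=U(x_k)$ and $F(x_k)=0$. By Proposition~\ref{propzero}(i), two of the $x_k$ are joined by a smooth path in $\{F=0\}$. By \eqref{lip}, its image under $U$ is a Lipschitz path of solutions, a contradiction.

\emph{Step 2. Setting up the induction for (ii).} For any $W_1,\dots,W_\nu$ we have the pointwise bound
\begin{equation}\label{ptw}
e(W_j)\le C_\nu\,e\Big(\sum_lW_l\Big)+C_\nu\sum_{l\ne j}\min\{e(W_j),e(W_l)\}.
\end{equation}
Indeed, the first term suffices where all the other $e(W_l)$ are much smaller than $e(W_j)$, and the second suffices elsewhere. So the bound on $\|W_j\|_X$ follows from the other assertions in (ii).

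Statement (ii) holds, with $\nu=0$, when $\int e(u)$ is small. Assume that it holds for $\int e(u)\le\Lambda$ and fails for $\int e(u)\le\Lambda+m_0/2$. Choose $u_k$ for which it fails with $C=k$ and $\theta=1/k$. Then $0<\delta_k:=\delta(u_k)\to0$ and $\|u_k\|_X$ is bounded away from zero. Form the bubble tree of $u_k$.

\emph{Step 3. Short necks.} Suppose that $\tau_k^{-1}\log(1/\delta_k)\to\infty$ along a subsequence. By \eqref{close}, Proposition~\ref{propzero}(ii) and \eqref{lip}, infinitely many $u_k$ lie within $\delta_k^{\theta/2}$ of a nonzero solution $U(x_k')$. This is a contradiction.

\emph{Step 4. A long neck.} Otherwise some neck has length $L\ge c\log(1/\delta_k)$. Let $B$ be the ball bounded by its middle sphere, and put $U=U(x_k)$, $U'=1_BU$ and $U''=U-U'$. Then
\[
U'-\cT(U')=1_B(U-\cT(U))+1_B\cT(U'')-1_{B^c}\cT(U').
\]
The part of $U$ in the middle half of the neck has norm $O(e^{-\kappa L/4})$. The other sources are separated from $\partial B$ by a factor $e^{L/4}$ in radius. By H\"older's inequality, their potentials on the opposite side of $\partial B$ also have norm $O(e^{-\kappa L/4})$. Hence $\delta(U')\le C\delta_k^{c'}$ for some $c'>0$, and likewise for $U''$.

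Each side of the neck carries a nonzero profile, so $\int e(U')$ and $\int e(U'')$ are at most $\Lambda$ for large $k$. Apply the induction hypothesis to both. By \eqref{ptw}, the solutions obtained from $U'$ have $\int_{B^c}e(W_j)\le C\delta_k^{c''}$, and those obtained from $U''$ have $\int_Be(W_j)\le C\delta_k^{c''}$. The two families together satisfy (ii) for $u_k$ with fixed constants, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thmS} and~\ref{thmH}]
Let $J$ be a bounded polynomial functional on $X$ that is invariant under translations and dilations, and whose derivative vanishes at every solution. Then $J(W)-J(W')=O(\|W-W'\|_X^2)$ for solutions, so $J$ is constant on equivalence classes. By Theorem~\ref{main}(i), it takes finitely many values on each bounded set of solutions.

For \eqref{EL}, take $u=cI_{2s}(u^p)$ with $r=p+1$, where $cI_{2s}=(-\Delta)^{-s}$, and
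\[
J=\tfrac p{p+1}\textstyle\int u^{p+1}-\tfrac c2\int u^pI_{2s}(u^p).
\]
At a solution, $J=\frac sn\|u\|_{\dot H^s}^2$. This proves Theorem~\ref{thmS}(i). Part (ii) follows from Theorem~\ref{main}(ii) and the three inequalities
\begin{gather*}
\delta(u)\le C\Gamma(u),\qquad\Big\|u-\sum_jW_j\Big\|_{\dot H^s}\le\Gamma(u)+C\Big\|u^p-\sum_jW_j^p\Big\|_{L^{(p+1)/p}},\\
\|W_j^{p-1}W_l\|_{L^{(p+1)/p}}\le CQ(W_j,W_l)^{1/(p+1)}\qquad(j\ne l).
\end{gather*}

A critical point of the HLS quotient with positive value is, up to constant factors, $(f,g)=(u^q,v^p)$, where $u=I_\alpha(v^p)$ and $v=I_\alpha(u^q)$. The value is $(\int u^{q+1})^{-\alpha/n}$. Take $r=(q+1,p+1)$ and
\[
J=\tfrac q{q+1}\textstyle\int u^{q+1}+\tfrac p{p+1}\int v^{p+1}-\int u^qI_\alpha(v^p).
\]
At a solution, $J=\frac\alpha n\int u^{q+1}=\frac\alpha n\int v^{p+1}$. Negative critical values are handled by changing the sign of $f$.

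For the Hartree equation take $u=cI_2(Vu)$ and $V=I_{n-4}(u^2)$, with $r=(\frac{2n}{n-2},\frac n2)$, and
\[
J=\textstyle\int Vu^2-\tfrac c2\int Vu\,I_2(Vu)-\tfrac14\int u^2I_{n-4}(u^2).
\]
At a solution, $J=\frac14\|\nabla u\|_{L^2}^2$, and this controls the norm in $X$.
\end{proof}

\section{Expansion of the Neck}\label{secneck}
The goal of this section is to prove Proposition~\ref{propneck}. The first terms in \eqref{out} are convergent power series in $e^{-L/D}$ with no constant term. So we only need to study the integral terms.

\subsection{Necks of Complex Length}
Let $\re L\ge10$ and $M=1+|\im L|$, and assume that
\begin{equation}\label{dom}
M^{n+1}\le e^{\kappa\re L/2}.
\end{equation}
We read \eqref{neck} and \eqref{out} on the polygonal contour with vertices $0$, $\frac12\re L$, $\frac12\re L+1+i\im L$ and $L$. The formula for $G_i(t-t')$ is selected by the sign of $\re(t-t')$. The data are defined on this contour, because $|e^{-t}|<\frac14$ wherever $t$ is not real, and similarly for $L-t$.

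If $\re t>0$ and $|t|\le M\re t$, then
\begin{equation}\label{ker}
|k_i(e^{-t}\omega,\omega')|\le CM^n\min\{1,\re t+|\omega-\omega'|\}^{\alpha_i-n}.
\end{equation}
To see this, let $\phi$ be the angle between $\omega$ and $\omega'$, and factor the quadratic expression in $k_i$ as $(1-e^{-t+i\phi})(1-e^{-t-i\phi})$. Each factor has modulus at least $c\min\{1,\re t\}$. If $\phi\ge2|t|$, it is also at least $c\phi$. Otherwise $\phi\le2M\re t$.

The factor $M^n$ in \eqref{ker}, and the factor $M$ from arc length, are needed only when $\re t'$ is within distance $2$ of $\frac12\re L$. For all other $t'$, either $t-t'$ is real or $|\re(t-t')|\ge1$. In that middle range $h_L\le Ce^{-\kappa\re L/2}$. By \eqref{dom} we therefore have, uniformly in $L$,
\[
\int\!\!\int|G_i(t-t',\omega,\omega')|\,h_L(t')^2\,d\omega'|dt'|\le Ch_L(t).
\]
In the same way, the integrals in \eqref{out} are bounded in $\cE$ when $|P_i(v)|\le h_L^2$.

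All monomials of $P$ have degree at least two. Hence, for small data, \eqref{neck} is a contraction in the norm $\sup|v|/h_L$. Its solution is a convergent power series in $(b,b')$. The term of degree $k$ in the integrals \eqref{out} has norm at most $C^k$ on data of norm at most one. Dominated convergence, applied term by term, gives the assertion about real $L\to\infty$.

\subsection{Structure of the Homogeneous Terms}
Fix $k$ and data of norm at most one. We make two approximations.

First, \eqref{neck} involves $b$ only through $(z,\omega)\mapsto b(z\omega)$ with $z\in[0,1]\cup\{|z|\le\frac14\}$. By Mergelyan's theorem and a partition of unity in $\omega$, this function is a uniform limit of polynomials in $z$ with continuous coefficients. The same holds for $b'$.

Second, we replace $k_i(y,\omega')$ by $k_i(\vartheta y,\omega')$ with $\vartheta<1$, and then by a Taylor polynomial in $y$ of high degree. Estimate \eqref{ker} persists uniformly. So the bound $C^k$ persists, and the approximate terms converge to the true ones for every $L$.

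After these approximations, the term of degree $k$ in $v$ is a finite sum of expressions
\[
t^{i}L^{j}e^{-(at+a'(L-t))/D}\phi(\omega),\qquad a,a',i,j\in\mathbb N .
\]
Indeed, this form is preserved by products and by the integrals over $(0,t)$ and $(t,L)$ in \eqref{neck}. Each integration raises $i+j$ by at most one, and a term of degree $k$ involves fewer than $k$ integrations.

Put $L=DT$. The term of degree $k$ in \eqref{out} is then $R_k(e^{-T},T)$, where
\[
R_k(\eps,T)=\sum_jR_{k,j}(T)\eps^j
\]
is a polynomial, of degree at most $k$ in $T$. By Cauchy's theorem this is also true for complex $L$. Thus, for some $\kappa_1\in(0,1]$ and $R_0$,
\begin{equation}\label{leaf}
\|R_k(e^{-T},T)\|\le C^k\qquad\text{if }\re T\ge R_0,\quad|\im T|\le e^{\kappa_1\re T}.
\end{equation}

\subsection{The Gevrey Estimate}
We now separate the two arguments of $R_k$. Let $T\in\C$ be arbitrary. Put $\gamma=2/\kappa_1$ and $\eps_k=c(k+|T|)^{-\gamma}$, with $c$ small. Take $\eps$ with $|\eps|=\eps_k$, and let $T_0=-\log\eps$ be the principal value. Let $q=\lceil(k+|T|)/k\rceil$.

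The $k+1$ points $T_0+2\pi iql$, $0\le l\le k$, satisfy the conditions in \eqref{leaf}, and they all correspond to the same $\eps$. Moreover $|T-T_0|\le Cqk$. Newton's interpolation formula for the polynomial $R_k(\eps,\cdot)$ gives $\|R_k(\eps,T)\|\le C^k$, with a larger $C$. Cauchy's estimate in $\eps$ yields
\begin{equation}\label{coef}
\|R_{k,j}(T)\|\le C^k\eps_k^{-j}.
\end{equation}
For $T$ as in \eqref{leaf} and all $K\ge1$, it follows that
\begin{equation}\label{rem}
\Big\|R_k(e^{-T},T)-\sum_{j<K}R_{k,j}(T)e^{-jT}\Big\|\le C^k(K+1)\big(2|e^{-T}|/\eps_k\big)^K .
\end{equation}
If $|e^{-T}|\le\eps_k/2$, this follows by summing the tail of the series. Otherwise we bound each term on the left separately, by \eqref{leaf} and \eqref{coef}.

These estimates are uniform in the approximations. A polynomial of degree at most $k$ is determined by its values at $k+1$ consecutive large integers. So \eqref{rem} shows, by induction on $j$, that each $R_{k,j}$ converges as the approximations are removed. Thus \eqref{coef} and \eqref{rem} hold for the true terms. These terms are bounded $k$-homogeneous polynomials in the data, and they are holomorphic in $T$.

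Finally, restrict to data of norm less than $\varrho_0$, where $C\varrho_0\le\frac12$, and put $p_j=\sum_kR_{k,j}$. By \eqref{coef}, $p_j$ is entire and $O((1+|T|)^{\gamma j})$. Hence it is a polynomial, and $p_0$ is constant. Letting $T\to\infty$ gives $p_0=S_\infty$. We sum \eqref{rem} over $k$, using $\sum_k2^{-k}(k+|T|)^{\gamma K}\le(CK|T|)^{\gamma K}$. This gives \eqref{gev} and proves Proposition~\ref{propneck}.\qed

\section{Zeros of Neck Functions}\label{seczero}
The goal of this section is to prove Proposition~\ref{propzero}. Apart from Definition~\ref{defneck}, the notation is independent of the previous sections.

We regard a sequence as a single point of an ultrapower $\sR$ of $\R$; see \cite{Goldblatt}. Ordinary (\emph{standard}) sets and functions extend to $\sR$. Sequences of sets and paths define \emph{internal} ones, to which the theorems of analysis transfer. We write $\st y$ for the real number infinitely close to a finite $y$. For elements of $\sR$, $y=o(\tau)$ means that $y/\tau$ is infinitesimal.

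\subsection{Loci and Branches}
Fix $x\in\sR^d$. Split the coordinates as $(a,t)$, where $t\in\R^m$ and $a(x)$ is finite. Let $\cL$ be the space of rational linear forms in $t$. The ring $\cA$ of \emph{admissible} functions is generated by
\begin{itemize}
\item the $t_i$, and the $e^\ell$ with $\ell\in\cL$;
\item the functions $F(a,T_1,\dots,T_q)$, where $F$ is a neck function centred at $\st a(x)$ and the $T_j\in\cL$ are positive and infinite at $x$.
\end{itemize}
An admissible function is analytic on a standard box $\{|a-\st a(x)|<\varrho,\ T_j>1/\varrho\}$. Its derivatives are admissible on the same box. We may adjoin any $y\in\sR$ as a new $a$-coordinate, using $1/y$ if $y$ is infinite. This does not change $m$.

For $f\in\cA^c$ and a $c\times c$ minor $\Delta$ of its Jacobian, let $M=\{f=0,\Delta\ne0\}$. The minors of order $c+1$ of $(f,g)$ that contain $\Delta$ have the form $X_jg$. Here $X_1,\dots,X_{d-c}$ are vector fields with admissible coefficients that span the tangent spaces of $M$.

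Let $\cO\subset\sR$ be a convex subring containing $\R$ and all $e^{\pm t_i(x)}$. Let $\fm$ be its maximal ideal. Admissible functions take values in $\cO$ on $x+\fm^d$. Suppose that $f(x)\in\fm^c$ and $\Delta(x)\notin\fm$. Then Newton's method shows that $M_x:=M\cap(x+\fm^d)$ is a graph over the coordinates not involved in $\Delta$.

\begin{definition}
In this situation, $M$ is a \emph{locus} of $x$ for $\cO$ if the following hold.
\begin{enumerate}[label=(L\arabic*)]
\item Every $g\in\cA$ with $g(x)\in\fm$ vanishes on $M$ near each point of $M_x$.
\item For every $u\in\cA$ with $u(x)\notin\fm$ and every small box, $M_x$ lies in the extension of a standard connected component of $M\cap\{u\ne0\}$ in that box.
\end{enumerate}
\end{definition}

The choice of the minor does not matter, since a second minor can be included in $u$.

We say that $x$ \emph{lies on a curve} if $x\in M$ for some $f$ with $c=d-1$. Let $\cH$ be the set of quotients $g/h$ with $g,h\in\cA$ and $h(x)\ne0$.

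\begin{definition}
A \emph{regular branch} through such a point $x$ is a standard analytic arc $\xi(\sigma)$, $\sigma>\sigma_0$, with $x=\xi(\sigma_*)$ for some infinite $\sigma_*$, which has the following properties. It extends holomorphically to half-strips. Along it, every $g\in\cH$ either vanishes identically, or is holomorphic and zero-free on half-strips, with $g'/g$ tending uniformly to a real constant. Finally, some element of $\cH$ equals $e^{-\sigma}$ along it.
\end{definition}

The last condition and the field $X_1$ show that $\cH$ is closed under $d/d\sigma$. So its elements are eventually monotone, and their limits are the standard parts of their values at $x$. Applying the definition to $a_i-\st a_i(x)$ and to $e^{T_j}$, we see that on half-strips $a\to\st a(x)$ and $\im T_j$ is bounded.

\begin{lemma}\label{repar}
Suppose that $\varphi\in\cH$ satisfies $\varphi(x)>0$ and $\sigma_*=o(\varphi(x))$. If we use $\varphi$ as the parameter, the branch is again holomorphic on half-strips. On them $g'/g\to0$ for every nonzero $g\in\cH$. In particular $|g|=e^{o(\re\varphi)}$. If $g/\varphi$ has a finite limit, then $g'$ tends to that limit.
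\end{lemma}

\begin{proof}
Since $\varphi'$ is monotone, it tends to $+\infty$. Since $\varphi''/\varphi'$ is bounded on half-strips, $\varphi$ is injective on discs of a fixed radius centred at large real $\sigma$. The image of such a disc contains a disc of radius $c\varphi'(\sigma)\to\infty$ centred at $\varphi(\sigma)$. The local inverses agree, and $d\sigma/d\varphi\to0$ on half-strips. This gives $g'/g\to0$. The last assertion follows on the real axis from l'H\^opital's rule, and then on half-strips because $g'\in\cH$.
\end{proof}

\begin{proposition}\label{AB}
\begin{enumerate}[label=\emph{(\Alph*)}]
\item The point $x$ has a locus for every $\cO$.
\item If $x$ is not standard and lies on a curve, then it lies on a regular branch. If some $t_i(x)$ is infinite, the parameter can be taken to be a form in $\cL$. Otherwise it can be taken to be $\log|\varphi|$, for any $\varphi\in\cH$ that is infinite at $x$.
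\end{enumerate}
\end{proposition}

\subsection{The Inductive Step}
For a positive infinite $\tau$, put $\val y=-\st(\log|y|/\tau)\in\R\cup\{\pm\infty\}$. We call $y$ \emph{flat} if $\val y=+\infty$. The ring $\cO_\tau=\{\val>-\infty\}$ has the flat elements as its maximal ideal. The ring $\cO_\tau^0=\{\val\ge0\}$ has maximal ideal $\{\val>0\}$. We consider two cases.

\emph{Case I.} Some $t_i(x)$ is infinite, and Proposition~\ref{AB} is known for smaller $m$. Choose a basis $\varphi_1,\dots,\varphi_l,\rho_1,\dots,\rho_{m-l}$ of $\cL$ such that
\begin{itemize}
\item $\tau=\varphi_1(x)$ is positive and comparable to $\max|t_i(x)|$;
\item $\rho(x)=o(\tau)$;
\item the entries of $v=\st(\varphi(x)/\tau)$ are linearly independent over $\Q$.
\end{itemize}
Let $\cA'$ be the admissible ring for the $a$-coordinates $(a,1/\varphi)$ and the $t$-coordinates $\rho$. By induction, $x$ has a locus $M'$ for $\cA'$ and $\cO_\tau^0$.

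\emph{Case II.} We have $t(x)=o(\tau)$, and $x$ has a locus $M'$ for $\cO_\tau^0$. Moreover $\max|w_i|=e^{-\tau}$, where $w$ is the displacement from $M'$ to $x$ defined in Step 1 below. Here we put $\cA'=\cA$, $\rho=t$, $l=1$ and $v=1$. We let $\varphi=\varphi_1$ be an auxiliary real variable, whose initial value is $\tau$.

\begin{lemma}\label{step}
In both cases $x$ has a locus $M$ for $\cO_\tau$. In Case I, $\dim M\ge\dim M'\ge1$. In Case II, $\dim M>\dim M'$. If in Case I we have $x\in M$ and $\dim M=1$, then $x$ lies on a regular branch with parameter $\varphi_1$.
\end{lemma}

\begin{proof}
\emph{Step 1. Expansions.} Let $E$ be the coordinate subspace singled out by the minor of $M'$, and let $c'=\dim E$. Write $x=z+w$ with $z\in M'$, $w\in E$ and $\val w>0$. Let $\bk\subset\sR$ be the field generated by the values at $z$ of the functions in $\cA'$. By (L1), $\val$ vanishes on $\bk\setminus\{0\}$, and a function of $\cA'$ that vanishes at $z$ vanishes on $M'$ near $z$.

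For $\beta\in\Q^l$ put $\eps^\beta=e^{-\beta\cdot\varphi(z)}$, and let $\eps_1=e^{-\varphi_1(z)}$. Then $\val\eps^\beta=\beta\cdot v$, which we call the \emph{value} of $\beta$. Distinct exponents have distinct values.

In Case I, a form $T$ occurring in a neck function equals $\beta\cdot\varphi$ plus a form in $\rho$. Either $\beta=0$ or $\beta\cdot v>0$, and in the second case we call $T$ \emph{large}. Given $g\in\cA$, insert \eqref{gev} for the large forms in $g(z+w)$ and apply Taylor's formula. We obtain
\[
\hat g=\sum_{\beta,j}g_{\beta,j}(z)\,\eps^\beta w^j .
\]
The coefficients belong to $\cA'[\varphi]$ and are all analytic on one box. They are real, by uniqueness of the expansion of a neck function. The exponents $\beta$ lie in finitely many translates of a finitely generated monoid whose generators have positive value. In Case II only $\beta=0$ occurs. Whenever $\val w>0$, the partial sums approximate $g(z+w)$ up to errors of arbitrarily large $\val$.

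Let $\bar\bk\subset\sR$ be the real closure of $\bk$, and let $\K$ be the completion of $\bar\bk(\eps^{\Q^l})$ for $\val$. It is complete, its residue field is real closed and its value group is divisible. Hence it is real closed. The Laurent polynomials $\bar\bk[\eps^{\Q^l}]$ are dense in it.

Fix a rational $\delta$ with $0<\delta<\val w$. Let $\TT$ be the Tate algebra over $\K$ in the variables $w/\eps_1^\delta$. Then $\hat g\in\TT$. Evaluation at our point $w$ maps $\TT$ to the completion of $\cO_\tau$ modulo flat elements. Its kernel $\fP$ is a prime ideal, and $\hat g\in\fP$ if and only if $g(x)$ is flat.

\emph{Step 2. The formal identity.} Choose $f\in\cA^c$, flat at $x$ and with a non-flat minor, with $c$ as large as possible. By maximality, if $g(x)$ is flat then so is every $X_jg(x)$.

The ring $\TT$ is regular and Noetherian \cite{BGR}. We use the Jacobian criterion in characteristic zero \cite[\S40]{Mats}: a regular system of parameters of $\TT_\fP$ has a Jacobian with respect to $w$ of full rank modulo $\fP$. Consequently, for any derivation $\partial$ of $\TT$ there are $b_i\in\TT_\fP$ such that $\partial+\sum b_i\partial_{w_i}$ annihilates these parameters. This derivation preserves $\fP\TT_\fP$, and so
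\begin{equation}\label{der}
\partial G\equiv-\sum_ib_i\partial_{w_i}G\pmod{\fP\TT_\fP}\qquad\text{for all }G\in\fP .
\end{equation}

The tangent fields of $M'$ act on $\bk$. They extend to $\bar\bk$, and by continuity to $\K$ and $\TT$, through the rule $\partial\eps^\beta=-\partial(\beta\cdot\varphi)\eps^\beta$. In Case II we set $\partial\varphi=0$. These derivations commute with taking expansions. Together with the $\partial_{w_i}$ they span all directions, through a matrix that is invertible over $\bk$. By \eqref{der}, $\partial_w\hat f$ has rank $c$ modulo $\fP$. Thus $c\le c'$, and we may take $\Delta$ to be the minor in $w_1,\dots,w_c$.

In Case II we even have $c<c'$. Suppose that $c=c'$, and apply \eqref{der} to $\partial=\eps_1\partial_{\eps_1}$, which annihilates $\hat f$. We get $b_i\equiv0$. But $\fP$ contains some $w_i\pm\eps_1$, and $\partial(w_i\pm\eps_1)=\pm\eps_1\notin\fP$, a contradiction.

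Let $I\subset\TT$ be the ideal generated by all $\hat g$ with $g(x)$ flat. Complete $\hat f$ to a regular system of parameters of $\TT_\fP$, and take dual derivations that are combinations of the $\partial_{w_i}$. Those dual to the added parameters annihilate $\hat f$. They are therefore combinations of the $X_j$, and they preserve $I\TT_\fP$. In the regular local ring $\TT_\fP/(\hat f)$, one of them lowers the order of any given nonzero non-unit. Hence the image of $I$ in this ring is zero. Since $I$ is finitely generated, there is $h\in\TT\setminus\fP$ with
\begin{equation}\label{formal}
h\hat g\in(\hat f)\qquad\text{whenever }g\in\cA\text{ and }g(x)\text{ is flat}.
\end{equation}

Now fix $g$ flat at $x$, $u$ not flat at $x$, and a box on which $f$, $g$ and $u$ are analytic. We shall join $M_x$, inside $M\cap\{u\ne0\}$ and inside the box, to a standard arc. We shall then show that $g$ vanishes on $M$ near this arc. This will prove (L1) and (L2).

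\emph{Step 3. Moving $w$ to an algebraic point.} Choose an integer $b>0$ that exceeds the valuations of $h,\hat\Delta,\hat u$ at $w$, and the negatives of the Gauss valuations of $\hat f,h,\hat\Delta,\hat u$. Take an integer $B$ that is large compared with $b$ and $\delta$. Approximate $\hat f$ and $h\hat\Delta\hat u$, up to valuation $B+1$, by polynomials $f^0$ and $U^0$ over $\bar\bk(\eps^{\Q^l})$. The set
\[
\{w'\in\sR^{c'}:\ |w_i'|\le\eps_1^\delta,\ \ |f^0(w')|\le\eps_1^B,\ \ |U^0(w')|\ge\eps_1^{3b}\}
\]
is semialgebraic over that field and contains $w$.

Semialgebraically connected components are path connected, and they are preserved under extension of real closed fields \cite[Chapters 2 and 5]{BCR}. So a semialgebraic path in this set joins $w$ to a point that is algebraic over $\bar\bk(\eps^{\Q^l})$. This point defines an element of $\K^{c'}$. After a further displacement of very large valuation, we may assume that its coordinates are Laurent polynomials.

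Along the path, $\val f\ge B$, while $h$, $\Delta$ and $u$ have valuation at most $5b$. Newton's method in $w_1,\dots,w_c$ turns it into an internal path in $M\cap\{u\ne0\}\cap(z+E)$ that starts in $M_x$. By Hensel's lemma, its end point corresponds to some $w^*\in\K^{c'}$ with
\[
\hat f(w^*)=0,\qquad(h\hat\Delta\hat u)(w^*)\ne0.
\]
The coordinates $w_j^*=P_j$ with $j>c$ are Laurent polynomials. By \eqref{formal}, the expansion of every function that is flat at $x$ vanishes at $w^*$.

\emph{Step 4. A normal form.} The point $w^*$ is a nondegenerate root of the square system $\bar f=(f,(w_j-P_j)_{j>c})$. Choose a matrix $A$ of Laurent polynomials with $\val(A\,\partial_w\bar f(w^*)-\mathrm{Id})>0$, and then a large integer $k$. Complete $(P_j)$ to a vector $P$ of Laurent polynomials with $\val(P-w^*)>k$. Put
\[
H(y)=\eps_1^{-k}A\,\bar f(z+P+\eps_1^ky).
\]
Its expansion is
\begin{equation}\label{H}
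\hat H=y+\sum_{\beta\cdot v>0}H_\beta(y)\,\eps^\beta,
\end{equation}
where the $H_\beta$ are polynomials in $y$. By Dickson's lemma, its exponents lie in a finitely generated monoid $\cM$ whose generators have positive value. We enlarge $\cM$ to contain the exponents of $P$, of $\eps_1$, and of the large forms in $f,g,u$. Iteration gives a formal root $y^*$ of $\hat H$, with exponents in $\cM$. For $G\in\cA$ write
\[
G^*=\hat G(P+\eps_1^ky^*)=\sum_\beta C_\beta(G)\,\eps^\beta .
\]
This is the value of $\hat G$ at $w^*$. So $G^*=0$ if $G(x)$ is flat, while $\Delta^*$ and $u^*$ are nonzero. We enlarge $\cM$ again, so that the exponents of each of these two series differ from its leading exponent by elements of $\cM$.

We now let $z$ vary. The coefficients of $A$ and $P$ lie in $\bk(\omega)$ for some $\omega\in\bar\bk$, with minimal polynomial $\pi$. Let $u_0\in\cA'$ be nonzero at $z$. We choose it to be divisible by the minor of $M'$, by the numerator of the discriminant of $\pi$, and by the denominators of $\pi$, $A$, $P$ and of the inverses of the leading coefficients of $\Delta^*$ and $u^*$. Put
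\[
M''=\{(z',\omega'):z'\in M',\ u_0(z')\ne0,\ \pi(z',\omega')=0\}.
\]
Let $\cR$ be the ring of functions on $M''$ generated by $\omega'$, $1/u_0$, the finitely many coefficients just used, and the coefficients in the expansions of $f,g,u$ and of all their derivatives. These are analytic on one box for $\cA'$, and we work in a box of half that size. An element of $\cR$ that vanishes at $(z,\omega)$ is a multiple of $\pi$ over $\bk$. By (L1) it vanishes on the whole component of $M''$ through $(z,\omega)$. Hence \eqref{H} and the identities $G^*=0$, for $G$ built from $f,g,u$ and their derivatives, hold throughout this component.

Fix a standard $\eta>0$ such that the generators of $\cM$ have positive scalar product with every vector within distance $\eta$ of $v$. Call a point of the component \emph{good} if
\begin{itemize}
\item $\varphi_1$ is positive and infinite, and $|\varphi/\varphi_1-v|<\eta$;
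\item $1/u_0$ and $e^{\pm\rho}$ are at most $e^{o(\varphi_1)}$ in size.
\end{itemize}
At a good point, every element of $\cR$ is at most $e^{o(\varphi_1)}$ in size, and our expansions remain asymptotic. So $H(y)=y+O(e^{-c_0\varphi_1})$ on the complex unit polydisc, for some $c_0>0$. Thus $H$ has a unique zero $y$ there, which is real and depends continuously on the point. Moreover
\[
\Psi=z'+P+\eps_1^ky
\]
lies in $M\cap\{u\ne0\}$ and in the box. At $(z,\omega)$, the point $\Psi$ is the end point found in Step 3.

\emph{Step 5. Moving $z$ to a standard arc.} We claim that $(z,\omega)$ is joined, through good points, to a point of a standard arc in $M''$ with the following properties. The arc is parametrized by $\sigma=\varphi_1\to\infty$. On half-strips it is holomorphic and stays in the domain of the coefficients, the elements of $\cR$ are at most $e^{o(\re\sigma)}$ in size, and $d\varphi/d\sigma\to v^*$ for some $v^*$ with $|v^*-v|\le\eta$.

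In Case II, property (L2) shows that $z$ lies in a standard component of $M'\cap\{u_0\ne0\}$. Over it, $M''$ is a finite covering. So an internal path in $M''$ joins $(z,\omega)$ to a standard point. We first increase the free variable $\varphi_1$ until all points of this path are good, and then follow the path. The arc consists of the standard point, with $\varphi_1=\sigma$.

In Case I, the differential of $\varphi_1$ on $M'$ does not vanish at $z$. Otherwise, by (L1) and (L2), $1/\varphi_1$ would be constant on a standard component, whereas it is a nonzero infinitesimal at $z$. In particular $\dim M'\ge1$. We include a nonzero tangential derivative of $1/\varphi_1$ among the factors of $u_0$.

Adjoin $1/u_0$ and $e^{\pm\rho}$ as coordinates. For each inequality $q>0$ that defines the half-size box or the condition $|\varphi/\varphi_1-v|<\eta$, adjoin a coordinate $y_q$ with $qy_q^2=1$. In this way we obtain a closed submanifold $Z$ of a Euclidean space, defined by equations $E_i=0$ with independent gradients. On $Z$ we have $d\varphi_1\ne0$. By Sard's theorem, choose a standard regular value $\zeta_0$ of the map
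\[
(\zeta,\mu)\longmapsto\zeta-\sum_i\mu_i\nabla E_i(\zeta)-\mu_0\nabla\varphi_1(\zeta),\qquad\zeta\in Z.
\]
Its preimage is a nonsingular curve.

Let $\zeta_1\in Z$ be our point. Consider its component in the set
\[
Z\cap\{\varphi_1=\varphi_1(\zeta_1)\}\cap\{|\zeta-\zeta_0|<|\zeta_1-\zeta_0|+1\}.
\]
All points of this component are good, because $|\zeta_1|\le e^{o(\tau)}$. The function $|\zeta-\zeta_0|$ attains its minimum on it. The minimizer, together with its Lagrange multipliers, lies on the above curve.

This curve is defined by admissible functions with only $m-l$ coordinates $t$. Here we centre the neck functions at the new point, and we adjoin as $a$-coordinates any of their arguments $T_j$ that are finite there. By (B) for $m-l$, the minimizer lies on a regular branch. Its parameter is a form in $\rho$ or $\log\varphi_1$, and so it is $o(\varphi_1)$ at the minimizer. Lemma~\ref{repar} proves the claim.

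If $\dim M'=1$, no minimization is needed, since $(z,\omega)$ already lies on a curve. In that case $v^*=v$.

\emph{Step 6. Formal vanishing implies vanishing.} Along this arc, $\Psi(\sigma)$ is a standard arc in $M\cap\{u\ne0\}$, and it is holomorphic on half-strips. The large forms have bounded imaginary parts there, so \eqref{gev} applies to them. Let $G$ be $g$ or an iterated derivative of $g$ along the fields $X_j$. Then $G(x)$ is flat, so $G^*=0$. We show that $G\circ\Psi\equiv0$. Write $\sigma'=\re\sigma$.

Choose $\varkappa\in\mathbb Z^l$ such that $\varkappa\cdot\beta$ is an integer for all exponents that occur, and is positive for the generators of $\cM$. Choose $c_1,\delta_1>0$ such that
\[
4c_1\,\varkappa\cdot\beta<\beta\cdot v^*,\qquad4\gamma\delta_1<\beta\cdot v^*
\]
for these generators. Here $\gamma$ is the largest exponent in \eqref{gev} among the neck maps involved. These choices do not depend on the width of the half-strip. Put $K=\lfloor e^{\delta_1\sigma'}\rfloor$.

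We introduce a complex variable $\zeta$. In the formulas for $H(y)$ and for $G(z+P+\eps_1^ky)$, make the following replacements:
\begin{itemize}
\item each explicit $\eps^\beta$ becomes $\eps^\beta\zeta^{\varkappa\cdot\beta}$;
\item each generator $e^{-\ell}$, where $\ell$ is $\beta\cdot\varphi$ plus a form in $\rho$, becomes $e^{-\ell}\zeta^{\varkappa\cdot\beta}$;
\item each $\bn(T)$, where $T$ is large with exponent $\beta$, becomes $\sum_{1\le j<K}p_j(T)(e^{-T}\zeta^{\varkappa\cdot\beta})^j$.
\end{itemize}
Call the results $H_K(\zeta,y)$ and $G_K(\zeta,y)$.

By the bound on $p_j$ and the choice of $K$, the truncated sums are exponentially small for $|\zeta|\le e^{2c_1\sigma'}$. So $H_K$ and $G_K$ are holomorphic there for $|y|\le1$, apart from a pole of order at most $K_0$ at $\zeta=0$. They are bounded by $e^{C_0\sigma'}$ for $1\le|\zeta|\le e^{2c_1\sigma'}$. The numbers $K_0$ and $C_0$ do not depend on $K$. The Laurent coefficients of order less than $K-K_0$ are those of the formal expansions, with $\eps^\beta$ replaced by $\eps^\beta\zeta^{\varkappa\cdot\beta}$.

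By \eqref{H}, $H_K$ has no pole. Let $|\zeta|\le e^{c_1\sigma'}$. Each of the first $j_0$ terms of the Taylor series of $H_K-y$ is then exponentially small. By Cauchy's estimate the rest is $O(e^{(C_0-c_1j_0)\sigma'})$. Fixing $j_0>C_0/c_1$, we see that $H_K-y$ is exponentially small. So $H_K$ has a unique zero $y_K(\zeta)$. It is holomorphic in $\zeta$, and it agrees with the formal root to order $K-K_0$.

Since $G^*=0$, the function $G_K(\zeta,y_K(\zeta))$ vanishes to order at least $K-2K_0$ at $\zeta=0$. The Schwarz lemma gives
\[
|G_K(1,y_K(1))|\le e^{C_0\sigma'-c_1(K-2K_0)\sigma'} .
\]
On the other hand, \eqref{gev} shows that $H_K(1,\cdot)$ and $G_K(1,\cdot)$ differ from the true functions by $O(e^{C_0\sigma'-c_2K\sigma'})$, for some $c_2>0$. The same bound then holds for the difference of the zeros. Therefore, on half-strips,
\[
|G(\Psi(\sigma))|\le\exp(-e^{\delta_1\re\sigma}).
\]
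Take a half-strip with $Y>\pi/\delta_1$. By the Phragm\'en--Lindel\"of principle, a holomorphic function with this decay vanishes identically. So $G\circ\Psi\equiv0$.

Thus $g$ vanishes to infinite order on $M$ along the arc. Hence it vanishes on the component of $M\cap\{u\ne0\}$, in the box, that contains the arc. This component is standard, and by Steps 3--5 its extension contains $M_x$. This proves (L1) and (L2).

\emph{Step 7. The branch.} Suppose that, in Case I, $x\in M$ and $\dim M=1$. Then $c=c'$ and $\dim M'=1$. The set $M\cap(z+E)$ is discrete, so the path in Step 3 is constant. No motion is needed in Step 5 either. Thus $x=\Psi(\sigma_*)$ and $v^*=v$.

Let $G\in\cA$ be arbitrary. Since $v^*=v$, we may enlarge $\cM$ to include the large forms of $G$. If $G^*=0$, then Step 6 gives $G\circ\Psi\equiv0$. Otherwise let $C_\beta\eps^\beta$ be the leading term of $G^*$. By Lemma~\ref{repar}, $G\circ\Psi=C_\beta\eps^\beta(1+o(1))$ on half-strips, and its logarithmic derivative tends to $-\beta\cdot v$. Finally $\varphi_1(\Psi(\sigma))=\sigma+o(1)$ on half-strips, so we may use it as the parameter.
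\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Proposition~\ref{AB}]
We argue by induction on $m$. Let $\cO_0$ be the smallest convex ring containing $\R$ and all $e^{\pm t_i(x)}$. If $t(x)$ is finite, then $\cO_0$ is the ring of finite numbers, and the point $\st x$ is a locus $M_0$. Otherwise Case I of Lemma~\ref{step} gives a locus $M_0$ for $\cO_0$, of positive dimension.

Suppose that $M_j$ is a locus for $\cO_j$. Write $x=z+w^j$ with $z\in M_j$, as in Step 1. At $z$, every admissible function is either zero or a unit of $\cO_j$. So $M_j$ is also a locus for every convex ring $\cO\supset\cO_j$ whose maximal ideal contains the entries of $w^j$.

If $w^j\ne0$, put $\tau=-\log\max_i|w_i^j|$. The ring $\cO_\tau^0$ is of the kind just described. Case II gives a locus $M_{j+1}$ for $\cO_{j+1}=\cO_\tau$, of larger dimension. The process therefore stops, with $w^J=0$ for some $J$. Given $\cO$, take the first $j$ for which the entries of $w^j$ lie in $\fm$. Then $\cO\supset\cO_j$, and $M_j$ is a locus for $\cO$. This proves (A).

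Now let $x$ be nonstandard and lie on a curve. If $t(x)$ is finite, admissible functions are analytic at $\st x$, and (B) is Puiseux's theorem. Otherwise, $M_J$ contains $x$, and by (L1) it lies in the curve near $x$. So $\dim M_J\le1\le\dim M_0$. Hence $J=0$, and (B) follows from the last assertion of Lemma~\ref{step}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propzero}]
Let $x$ be the point defined by the sequence $x_k$, with $t=T$.

For (i), take a locus $M$ for $\cO=\sR$, so that $\fm=0$. By (L1) and (L2), $x$ lies in the extension of a standard connected analytic submanifold of the box on which $F=0$. This submanifold contains infinitely many $x_k$.

For (ii), let $\delta$ be the point defined by $\delta_k$, and take $\cO=\cO_\tau^0$ with $\tau=\log(1/\delta)$. This ring contains $e^{\pm T_j(x)}$, and the entries of $F(x)$ lie in $\fm$. By (L1), $F$ vanishes at a point $x'\in x+\fm^d$. This means that $|x-x'|\le\delta^\theta$ for some standard $\theta>0$.
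\end{proof}

\appendix
\section{Compactness and Decay}
For completeness we prove two standard facts for general critical polynomial systems. The arguments are those of \cite{Struwe,Gerard,Hedberg,BL} and \cite{CLO}.

\begin{lemma}\label{profile}
For $W\in X$, the operator $\cT'(W)$ is compact. If $u_k$ is bounded in $X$ and $\delta(u_k)\to0$, then along a subsequence
\[
u_k=\sum_{j=1}^\nu W_j[z_j^k,\lambda_j^k]+o(1),
\]
where the $W_j$ are nonzero solutions and the frames are pairwise inequivalent.
\end{lemma}

\begin{proof}
By density we may assume that $\partial_jP_i(W)$ is bounded and has compact support. If $u_j$ occurs in $P_i$, then $r_j>r_i^*$. Compactness therefore follows from the subcritical compactness of Riesz potentials.

Write $|x|^{\alpha-n}=\int_0^\infty\rho^{\alpha-n}\phi(x/\rho)\,d\rho/\rho$ with a radial bump function $\phi$. Put
\[
\|f\|_*=\sup_{z,\rho}\rho^{n/r^*-n}\Big|\int f\,\phi\big((\cdot-z)/\rho\big)\Big|.
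\]
Splitting the integral in $\rho$ at the best place gives $|I_\alpha f|\le C(Mf)^{r^*/r}\|f\|_*^{1-r^*/r}$, where $M$ is the maximal function. So if $u_k$ does not tend to zero, then in some frame $P(u_k)$ has a nonzero weak limit.

Work in that frame. Since $u_k=\cT(u_k)+o(1)$, a subsequence converges weakly and almost everywhere to some $W$. Then $P(u_k)\rightharpoonup P(W)$, and $W$ is a nonzero solution. By the Brezis--Lieb lemma,
\[
\int e(u_k-W)=\int e(u_k)-\int e(W)+o(1).
\]
The mixed monomials in $W$ and $u_k-W$ tend to zero in $L^{r_i^*}$, so $\delta(u_k-W)\to0$. We repeat the argument with $u_k-W$. The process stops, because $\int e(W)\ge m_0$. Each remainder tends weakly to zero in all the earlier frames, so each new frame is inequivalent to them.
\end{proof}

\begin{lemma}\label{decay}
The cylindrical form $v$ of a solution, about any centre, is continuous and satisfies $|v|\le Ce^{-\kappa|t|}$.
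\end{lemma}

\begin{proof}
The kernel $e^{\kappa|t|}G_i$ decays exponentially and has a Riesz singularity of order $\alpha_i$. Write $P_i(v)=\sum_jV_{ij}v_j$, where $V_{ij}$ belongs to the Lebesgue space dictated by scaling. Its exponent is finite, because all monomials have degree at least two. Split $V=V'+V''$, with $V'$ small and $V''$ bounded with compact support.

For small $\eta>0$, define $r_i(\eta)$ by $1/r_i(\eta)=1/r_i-\eta$. By the HLS inequality, $h\mapsto G*(V'h)$ is a contraction both on $\prod L^{r_i}$ and on $\prod e^{-\kappa|t|}L^{r_i(\eta)}$. The function $G*(V''v)$ belongs to both spaces. Hence so does $v$.

Now use the norms $\sup_te^{\kappa|t|}\|v_i\|_{L^q([t,t+1]\times S^{n-1})}$. Every monomial has at least two factors. So each application of $v=G*P(v)$ increases $\eta$ by a fixed amount, where a component is bounded once $\eta>1/r_i$. After finitely many steps $e^{\kappa|t|}v$ is bounded. Continuity then follows from the equation.
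\end{proof}

\end{document}
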